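# Approximation scheme and computational hardness for correlation-robust auctions with marginal constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study single-item auctions in which the seller knows the marginal law of each bidder's value and maximizes the expected revenue under the worst coupling of these laws. For general marginals, only constant-factor approximations were known. We prove that some auction using only the $k+1$ highest bids attains a fraction $1-8/k$ of the optimal guarantee, and that the order $1/k$ is sharp. This yields a deterministic polynomial-time approximation scheme (PTAS), with no assumption on the shape of the marginals or on the number of bidders. The algorithm also returns upper and lower bounds for the optimal guarantee and a worst-case coupling for the computed auction. Moreover, we prove that computing the optimal guarantee exactly is #P-hard, even when every marginal has at most three atoms.

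## 1. Introduction

The revenue of an auction depends on the joint law of the bidders' values. When the values are independent, the optimal auction is given by Myerson [17]. When they are dependent, the joint law is an object of exponential size which a seller can rarely estimate, even if data on each individual bidder are plentiful. The correlation-robust framework of Carroll [4] addresses this situation. The seller is given only the marginals $\mu_1,\ldots,\mu_n$ and solves

$$\max_{\text{truthful auctions}}\ \ \min_{\text{couplings of }\mu_1,\ldots,\mu_n}\ \ \text{expected revenue}.$$

The input of this problem is short, but both the auction and the coupling have exponentially many entries. Gravin and Lu [12] named the case of several correlated buyers, and the computational complexity of optimal mechanisms, among the open problems of the framework. Bei, Gravin, Lu, and Tang [3] took up the single-item auction and obtained constant-factor approximations. To our knowledge, it has remained open whether the problem can be solved in polynomial time, exactly or to arbitrary relative accuracy. The goal of this paper is to answer both questions.

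Our method adapts the central idea of Neufeld and Xiang [18] for two-stage distributionally robust optimization with fixed marginals. They eliminate the coupling in two complementary ways. On the decision maker's side, it is replaced by one univariate potential per marginal. On the adversary's side, it is replaced by the law of an auxiliary variable, which is tied to each marginal by a separate two-marginal transport problem. A full coupling is then recovered by gluing.

In [18] the auxiliary variable comes from the convexity of the second-stage cost. Auction revenue is not convex in the bids, so no such variable is available at the outset. We use the potentials to create one: they show how to modify an optimal auction, at a small loss, so that its revenue depends only on the few highest bids.

### Literature review

Carroll [4] and Gravin and Lu [12] solved the correlation-robust problem for a single additive buyer by duality arguments. For a unit-demand buyer, Babaioff et al. [2] showed that optimal item prices are NP-hard to approximate within a factor $n^{1/2-\varepsilon}$. For single-item auctions with identical marginals, He and Li [14] and Zhang [20] established the asymptotic optimality of second-price auctions. Under regularity conditions, they also proved that suitable random reserves are optimal among auctions that sell only to a highest bidder, and Zhang proved this among all auctions when there are two bidders.

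The closest work is [3], which allows arbitrary marginals. It proves that sequential posted prices are a $4.78$-approximation, and it extends results on the approximation ratio and the tractability of lookahead auctions to the robust model. A $k$-lookahead auction sells only to one of the $k$ highest bidders. For a known joint law, Ronen [19] proved that the case $k=1$ earns half of the optimal revenue. Dobzinski, Fu, and Kleinberg [7] and Chen, Hu, Lu, and Wang [6] obtained better ratios for larger $k$, with limit $e/(e+1)$. Dobzinski and Uziely [8] showed that this limit cannot be improved. Hence, no analysis of lookahead auctions that treats each joint law separately can give a PTAS. We show that this barrier disappears in the robust model.

Several of our tools have precedents. The decoupling of marginals in [18] builds on work including [15, 5]. Setting aside a random agent as a residual claimant is a device from budget-balanced mechanism design [10], and the order in which we screen bidders is in the spirit of clock auctions [16]. Our hardness proof passes from a pointwise problem to a problem with marginals by convex minimization, following Altschuler and Boix-Adserà [1]. Knapsack-type expectations were used to prove the hardness of Bayesian mechanism design in [11].

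### Contributions and organization of this paper

1. We bound the total upward fluctuation of the optimal potentials, independently of the number of bidders (Theorem 3.1). We deduce that $k$-lookahead auctions lose at most a fraction $8/k$ of the optimal guarantee, and we show that they can lose a fraction arbitrarily close to $1/(2k)$ (Theorem 3.2).
2. We give a PTAS for arbitrary finitely supported marginals (Theorem 4.2). It extends, with an arbitrarily small additive error, to bounded marginals that are not discrete (Corollary 4.3).
3. We prove that computing the optimal guarantee is #P-hard for marginals with at most three atoms (Theorem 5.1).

Section 2 introduces the model. Section 3 contains the primal and dual formulations and the lookahead theorem. Section 4 presents the algorithm, and Section 5 the hardness result. All proofs are in the appendix.

## 2. Model for correlation-robust auctions

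### 2.1. Settings

We write $[n]:=\{1,\ldots,n\}$ and $(a)^+:=\max\{a,0\}$, and we let $u\vee v$ denote the componentwise maximum. The profile $(t,v_{-i})$ is obtained from $v$ by replacing $v_i$ with $t$. The set of probability measures on $Y$ is denoted by $\mathcal P(Y)$.

**Setting 2.1.** We make the following assumptions.

- **(A1)** There are $n\ge2$ bidders. The value of bidder $i$ has law $\mu_i\in\mathcal P(\Omega_i)$, where $\Omega_i\subset\mathbb R_+$ is finite and non-empty. We let $\Omega:=\Omega_1\times\cdots\times\Omega_n$ and let $\Gamma(\mu)\subseteq\mathcal P(\Omega)$ be the set of couplings of $\mu=(\mu_1,\ldots,\mu_n)$.
- **(A2)** A *mechanism* consists of allocation probabilities $x:\Omega\to\mathbb R_+^n$ with $\sum_i x_i\le1$ and expected payments $p:\Omega\to\mathbb R^n$. It is dominant-strategy incentive compatible and ex post individually rational, that is,
$$v_ix_i(v)-p_i(v)\ge\big(v_ix_i(t,v_{-i})-p_i(t,v_{-i})\big)^+\qquad\forall v\in\Omega,\ i\in[n],\ t\in\Omega_i.$$
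- **(A3)** In computational statements, all values and probabilities are rational numbers given in binary, with total length $L$.

The correlation-robust auction problem is

$$V(\mu):=\sup_{(x,p)}\ \min_{\pi\in\Gamma(\mu)}\int_\Omega\sum_{i=1}^np_i\,\mathrm d\pi. \tag{CRA}$$

The inner minimum is called the *guarantee* of the mechanism. We write $V$ when $\mu$ is fixed.

Let $\mathcal X$ be the polytope of all $x:\Omega\to\mathbb R^n_+$ with $\sum_ix_i\le1$ such that each $x_i$ is non-decreasing in $v_i$. For a finite set $T\subset\mathbb R_+$ and a non-decreasing $y:T\to[0,1]$, define

$$P[y](t):=\sum_{s\in T,\,s\le t}s\big(y(s)-y(s^-)\big)=\int_0^{y(t)}\min\{s\in T:y(s)\ge\alpha\}\,\mathrm d\alpha, \tag{2.1}$$

where $s^-$ is the predecessor of $s$ in $T$, and $y(s^-):=0$ for $s=\min T$. For $x\in\mathcal X$, let

$$p_i^x(v):=P[x_i(\cdot,v_{-i})](v_i),\qquad R_x:=\sum_{i=1}^np_i^x.$$

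Both are linear in $x$. The next lemma is standard [17].

**Lemma 2.2.** *Under Setting 2.1, the following statements hold.*

(i) *Every mechanism $(x,p)$ satisfies $x\in\mathcal X$ and $p\le p^x$. Conversely, $(x,p^x)$ is a mechanism for every $x\in\mathcal X$.*

(ii) *$V(\mu)$ does not change if points of zero mass are added to the sets $\Omega_i$.*

We therefore identify mechanisms with elements of $\mathcal X$. When dealing with lookahead auctions, we also assume that $\Omega_1=\cdots=\Omega_n=G$, and we let $m:=|G|$.

Let $1\le k<n$. We rank the bidders by decreasing bid, breaking ties in favor of smaller indices. The *record* $\rho(v)$ is the list of the first $k+1$ bidders together with their bids. Let $S(v)$ be the set of the first $k$ bidders, and let $w(v)$ be the bid of the $(k+1)$-th. We define

$$\mathcal X_k:=\big\{x\in\mathcal X:\ x(v)\text{ depends only on }\rho(v),\ \ x_i(v)=0\ \ \forall i\notin S(v)\big\},$$

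and we let $V_k$ be the largest guarantee in $\mathcal X_k$. This class is smaller than the usual class of $k$-lookahead auctions, which may read all bids.

### 2.2. Examples

**Example 2.3** (Second-price auction). Selling to the first-ranked bidder whenever that bid meets a reserve price defines an element of $\mathcal X_1$. Since $\mathcal X_1$ is convex, the reserve may be random.

**Example 2.4** (A low bidder who matters). Let $n=k+1$ and $H\ge3$. Bidder $j\in[k]$ has value $H^j$ with probability $1/(kH^j)$, and value $1+1/H$ otherwise. Bidder $k+1$ has value $1$. Sell to the largest $j$ with $v_j=H^j$ and, if there is none, to bidder $k+1$. The revenue is at least

$$1+\sum_{j=1}^k(H^j-H^{j-1})\mathbf 1_{\{v_j=H^j\}},$$

so $V\ge2-1/H$. The lowest bidder is useful here because selling to this bidder creates no information rent at other profiles.

## 3. Primal and dual formulations

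For *potentials* $\psi_i:\Omega_i\to\mathbb R$, we write $\Psi(v):=\sum_i\psi_i(v_i)$. A *median* of $\mu_i$ is a point $z_i\in\Omega_i$ with $\mu_i([0,z_i])\ge\frac12$ and $\mu_i([z_i,\infty))\ge\frac12$.

**Theorem 3.1** (Primal and dual formulations of (CRA)). *Under Setting 2.1, consider*

$$\underset{x\in\mathcal X,\ \psi_1,\ldots,\psi_n}{\text{maximize}}\ \ \sum_{i=1}^n\int\psi_i\,\mathrm d\mu_i\quad\text{subject to}\quad\Psi(v)\le R_x(v)\ \ \forall v\in\Omega, \tag{Primal}$$

$$\underset{\pi\in\Gamma(\mu)}{\text{minimize}}\ \ \max_{x\in\mathcal X}\int R_x\,\mathrm d\pi. \tag{Dual}$$

*Then, the following statements hold.*

(i) *Both problems have optimizers, and both optimal values equal $V$.*

(ii) *(Primal) has an optimizer in which all potentials are non-decreasing.*

(iii) *For every such optimizer and for all medians $z_1,\ldots,z_n$,*
$$\max_{i\in[n]}z_i\le2V,\qquad\sum_{i=1}^n\int\big(\psi_i-\psi_i(z_i)\big)^+\,\mathrm d\mu_i\le2V.$$

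Statement (i) is linear programming duality. Statement (ii) implies that raising bids artificially cannot reduce the revenue certified by the potentials. Statement (iii) provides a budget that does not grow with $n$, so a bidder drawn at random from a large group contributes little. These properties lead to our main structural result.

**Theorem 3.2** (Near-optimality of lookahead auctions). *The following statements hold.*

(i) *For all marginals in Setting 2.1 and all $1\le k<n$,*
$$\Big(1-\frac8k\Big)V\le V_k\le V.$$

(ii) *In Example 2.4, every mechanism that sells only to the $k$ highest bidders has guarantee at most $2-\frac1k+\frac3H$. Hence, the constant $8$ in (i) cannot be replaced by any constant below $\frac12$.*

The auction in the proof of (i) works as follows. It sets aside one of the top $k$ bidders and fixes a price $q\ge w(v)$ that this bidder accepts. It then simulates an optimal auction, with the bid of this bidder and all bids below $q$ replaced by $q$. Whatever the simulation assigns to a replaced bid is sold to the bidder who was set aside. The only potential that can decrease is the potential of that bidder.

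The difficulty is that potentials may be very steep below their medians, where Theorem 3.1(iii) gives no control. We therefore set aside only bidders who pass a personal threshold. If too few bidders pass, then raising the bids of the others increases the potentials by enough to pay for the lost sale.

## 4. Approximation algorithm

We now use the record as the auxiliary variable. Let $\mathcal R:=\rho(G^n)$, so that $|\mathcal R|\le(nm)^{k+1}$. Suppose that $r\in\mathcal R$ ends with bidder $i_0$ and bid $w$. If bidder $i$ is listed in $r$, let $B_i(r)$ be the singleton consisting of that bidder's bid. Otherwise, let

$$B_i(r):=\{t\in G:\ t<w,\text{ or }t=w\text{ and }i>i_0\}.$$

Then $\rho^{-1}(r)=B_1(r)\times\cdots\times B_n(r)$. This product structure separates the marginals.

**Lemma 4.1** (Decoupling). *Let $1\le k<n$. The following statements hold.*

(i) *For $x\in\mathcal X_k$, the revenue $R_x(v)$ depends only on $r=\rho(v)$, and we denote it by $R_x(r)$. The set $\mathcal X_k$ and the linear forms $x\mapsto R_x(r)$ have explicit descriptions with $(nm)^{O(k)}$ variables and linear constraints.*

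(ii) *The optimal value of the following linear program is $V_k$, and the $x$-component of every optimizer has guarantee $V_k$:*

$$\begin{aligned}\underset{x\in\mathcal X_k,\ (\psi_i),\ (\xi_i)}{\text{maximize}}\quad&\sum_{i=1}^n\int\psi_i\,\mathrm d\mu_i\\ \text{subject to}\quad&\psi_i(t)\le\xi_i(r)&&\forall r\in\mathcal R,\ i\in[n],\ t\in B_i(r),\\&\textstyle\sum_{i=1}^n\xi_i(r)\le R_x(r)&&\forall r\in\mathcal R.\end{aligned} \tag{LP-$k$}$$

(iii) *The guarantee of $x\in\mathcal X_k$ is the optimal value of the linear program*

$$\begin{aligned}\underset{\tau\in\mathcal P(\mathcal R),\ (\gamma_i)}{\text{minimize}}\quad&\sum_{r\in\mathcal R}R_x(r)\tau(r)\\\text{subject to}\quad&\gamma_i\text{ is a coupling of }\mu_i\text{ and }\tau&&\forall i\in[n],\\&\gamma_i(t,r)=0&&\forall i\in[n],\ r\in\mathcal R,\ t\notin B_i(r).\end{aligned} \tag{4.1}$$

*Given an optimizer, a worst-case coupling for $x$ is obtained by drawing $r\sim\tau$ and then drawing $v_i\sim\gamma_i(\cdot,r)/\tau(r)$ independently for $i\in[n]$.*

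Lemma 4.1 is the counterpart of the gluing argument in [18], and it is related to the tractability results for lookahead auctions in [3]. It is Theorem 3.2 that turns it into an approximation scheme.

> **Algorithm 1: Computation of an approximately optimal auction.**
>
> **Input:** $\mu_1,\ldots,\mu_n\in\mathcal P(G)$ and $\varepsilon\in(0,1)$.
> **Output:** $\hat x$, $\hat\pi$, $V^{\rm LB}$, $V^{\rm UB}$.
>
> 1. Set $k\leftarrow\lceil8/\varepsilon\rceil$.
> 2. If $k\ge n$, solve (Primal) to obtain $\hat x$, minimize $\int R_{\hat x}\,\mathrm d\pi$ over $\Gamma(\mu)$ to obtain $\hat\pi$, and return these with $V^{\rm LB}=V^{\rm UB}=V$.
> 3. Solve (LP-$k$) to obtain $\hat x$ and $V_k$. Set $V^{\rm LB}\leftarrow V_k$ and $V^{\rm UB}\leftarrow V_k/(1-8/k)$.
> 4. Solve (4.1) with $x=\hat x$, and let $\hat\pi$ be given by the sampling procedure in Lemma 4.1(iii).

**Theorem 4.2** (Properties of Algorithm 1). *Under Setting 2.1, the following statements hold.*

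(i) *Algorithm 1 is deterministic and runs in time $(nm)^{O(1/\varepsilon)}L^{O(1)}$.*

(ii) *It holds that $(1-\varepsilon)V^{\rm UB}\le V^{\rm LB}\le V\le V^{\rm UB}$.*

(iii) *The mechanism $\hat x$ has guarantee $V^{\rm LB}\ge(1-\varepsilon)V$, and $\hat\pi$ is a worst-case coupling for $\hat x$.*

Discreteness of the marginals can be removed by rounding.

**Corollary 4.3** (Non-discrete marginals). *Let $\mu_1,\ldots,\mu_n$ be Borel probability measures on $[0,\bar v]$. Define $V(\mu)$ by (CRA), using Borel mechanisms on $[0,\bar v]^n$ and an infimum over couplings. For $\delta>0$, let $\mu_i^\delta$ be the law of the $i$-th value rounded down to $G:=\delta\mathbb Z\cap[0,\bar v]$. Apply Algorithm 1 to $\mu^\delta$, and run its output on the rounded-down bids. This defines a mechanism with guarantee at least $V^{\rm LB}$, and*

$$V^{\rm LB}\le V(\mu)\le V^{\rm UB}+\delta.$$

## 5. Computational hardness

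### 5.1. Hardness of exact computation

**Theorem 5.1** (#P-hardness). *The following problem is #P-hard under polynomial-time Turing reductions: given marginals with at most three atoms each and a rational $\delta>0$ in binary, compute a number within $\delta$ of $V(\mu)$. In particular, computing $V(\mu)$ exactly is #P-hard.*

We reduce from the problem of counting the sets $S\subseteq[N]$ with $\sum_{j\in S}a_j\le b$, for positive integers $a_1,\ldots,a_N$ and an integer $b\geq 0$. This problem is #P-hard; see, e.g., [9]. Let $A:=\sum_ja_j$ and assume that $b\le A$. Define

$$\kappa_0:=1-\frac bA,\qquad\kappa_j:=\frac{a_j}A\quad\forall j\in[N],\qquad\kappa(S):=\sum_{j\in S}\kappa_j,$$

$$\phi(S):=\min\{\kappa_0,1-\kappa(S)\},\qquad\bar\phi:=2^{-N}\sum_{S\subseteq[N]}\phi(S).$$

Let $\eta:=1/(2^{N+2}A)$, $H:=42N/\eta^2$, and $H_j:=H^{j+1}$. We consider bidders $0,1,\ldots,N$ with

$$\Omega_0:=\{\eta,H_0\},\qquad\Omega_j:=\{1,2,H_j\}\quad\forall j\in[N],$$

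and we fix the potentials

$$\begin{aligned}&\psi_0(\eta):=0,\qquad\psi_j(1):=0,\qquad\psi_j(2):=(2-\eta)\kappa_j&&\forall j\in[N],\\&\psi_j(H_j):=(1-\kappa_j)H_j-3H^j&&\forall\,0\le j\le N.\end{aligned}$$

**Proposition 5.2.** *The number $c^*:=\max_{x\in\mathcal X}\min_{v\in\Omega}\{R_x(v)-\Psi(v)\}$ satisfies*

$$\Big|c^*-\frac\eta2-\eta\bar\phi\Big|\le\frac{\eta^2}2.$$

The large value $H_j$ forces the allocation of bidder $j$ at the low profiles to be at most about $\kappa_j$. Bidder $0$ buys the remaining capacity, up to $\kappa_0$, and this produces the function $\phi$. Small sales at price $1$ shift revenue between neighboring profiles, so that only the average of $\phi$ matters. Theorem 5.1 follows because $c^*$ can be recovered from the convex function $\mu\mapsto V(\mu)$.

### 5.2. Discussions

Unless $\mathrm{FP}=\#\mathrm P$, Theorems 4.2 and 5.1 show that (CRA) can be solved in polynomial time to every fixed relative accuracy, but not exactly. The following finer questions are not resolved here.

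- Theorem 5.1 uses exponentially small errors, so it does not exclude a running time polynomial in $L$ and $1/\varepsilon$. By Theorem 3.2(ii), increasing the depth of the lookahead will not by itself achieve this.
- The best constant in Theorem 3.2(i) lies between $\frac12$ and $8$.
- Our mechanisms, like the benchmark in (CRA), may be randomized. We make no claim about deterministic mechanisms.

## Appendix A. Proof of theoretical results

### A.1. Results about a single bidder

**Lemma A.1.** *Let $T\subset\mathbb R_+$ be finite, let $y:T\to[0,1]$ be non-decreasing, and let $t\in T$. The following statements hold.*

(i) *$0\le P[y](t)\le t\,y(t)$.*

(ii) *If $t_0\in T$ and $t_0\le t$, then $P[y\mathbf 1_{[t_0,\infty)}](t)\ge\max\{P[y](t),\,t_0\,y(t)\}$.*

(iii) *If $\sigma:T\to T$ is non-decreasing and $\sigma(s)\le s$ for all $s$, then $P[y\circ\sigma](t)\ge P[y](\sigma(t))$.*

*Proof.* Let $s(\alpha)$ be the integrand in (2.1). For $0<\alpha\le y(t)$, we have $0\le s(\alpha)\le t$, which gives (i). In (ii), the integrand becomes $\max\{s(\alpha),t_0\}$. In (iii), both integrals run over $(0,y(\sigma(t))]$, and $y(\sigma(s))\ge\alpha$ implies $s\ge\sigma(s)\ge s(\alpha)$. ∎

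### A.2. Proof of results in Section 2

*Proof of Lemma 2.2.* Fix $i$ and $v_{-i}$, and suppress them from the notation. Adding the incentive constraints between two types $s<t$ gives $(t-s)(x(t)-x(s))\ge0$, so $x$ is non-decreasing. The constraint of type $s$ against $s^-$ gives $p(s)-p(s^-)\le s(x(s)-x(s^-))$. Summing these inequalities and using individual rationality of the lowest type yields $p\le p^x$.

Conversely, draw $\alpha$ uniformly from $[0,1]$ and post the price $\min\{s:x(s)\ge\alpha\}$, making no offer if the set is empty. By (2.1), truthful acceptance gives allocation $x$ and expected payment $p^x$. The price does not depend on the bidder's own bid, so (A2) holds. This proves (i).

For (ii), a mechanism on the larger space restricts to a mechanism on $\Omega$. In the other direction, let $\sigma_i(t)$ be the largest element of $\Omega_i$ not exceeding $t$, or $\min\Omega_i$ if there is none. For $x\in\mathcal X$, the rule

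$$x_i'(v):=x_i(\sigma_1(v_1),\ldots,\sigma_n(v_n))\,\mathbf 1_{\{v_i\ge\min\Omega_i\}}$$

is feasible and monotone on the larger space. By (2.1), it has the same payments as $x$ on $\Omega$. ∎

### A.3. Proof of results in Section 3

*Proof of Theorem 3.1.* For fixed $x$, linear programming duality gives

$$\min_{\pi\in\Gamma(\mu)}\int R_x\,\mathrm d\pi=\max\Big\{\sum_i\int\psi_i\,\mathrm d\mu_i:\ \Psi\le R_x\text{ on }\Omega\Big\}. \tag{A.1}$$

The function $(x,\pi)\mapsto\int R_x\,\mathrm d\pi$ is bilinear on a product of polytopes. Statement (i) thus follows from (A.1), Lemma 2.2(i), and the minimax theorem.

To prove (ii), let $(x,\psi)$ be an optimizer, and let $\sigma_i(t)$ be the largest maximizer of $\psi_i$ on $\Omega_i\cap[0,t]$. Then $\sigma_i$ is non-decreasing and $\sigma_i(t)\le t$. The function $\psi_i':=\psi_i\circ\sigma_i$ is non-decreasing and satisfies $\psi_i'\ge\psi_i$. Let $\sigma(v):=(\sigma_i(v_i))_{i\in[n]}$ and $x':=x\circ\sigma\in\mathcal X$. Lemma A.1(iii) gives

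$$R_{x'}(v)\ge R_x(\sigma(v))\ge\sum_i\psi_i'(v_i).$$

Hence, $(x',\psi')$ is also an optimizer.

We now prove (iii). Posting the price $z_i$ to bidder $i$ earns at least $z_i/2$ under every coupling, so $z_i\le2V$.

Let $(x,\psi)$ be an optimizer with non-decreasing potentials, and let $\pi^*$ be an optimizer of (Dual). For $u\in\Omega$, define $x^u\in\mathcal X$ by

$$x^u_i(v):=x_i(v\vee u)\,\mathbf 1_{\{v_i\ge u_i\}}.$$

By Lemma A.1(ii), $p_i^{x^u}(v)\ge p_i^x(v\vee u)$ whenever $v_i\ge u_i$. For each $i$, at least one of $v_i\ge u_i$ and $u_i\ge v_i$ holds, and all payments are non-negative. Therefore,

$$\Psi(v\vee u)\le R_x(v\vee u)\le R_{x^u}(v)+R_{x^v}(u).$$

Let $Y$ and $Y'$ be independent with law $\pi^*$. Every element of $\mathcal X$ earns at most $V$ under $\pi^*$. Conditioning on one variable at a time, we get $\mathbb E[\Psi(Y\vee Y')]\le2V$. On the other hand, $\mathbb E[\Psi(Y)]=V$, and monotonicity gives

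$$\psi_i(Y_i\vee Y_i')=\psi_i(Y_i)+\big(\psi_i(Y_i')-\psi_i(Y_i)\big)^+.$$

It follows that

$$V\ge\sum_i\mathbb E\big[(\psi_i(Y_i')-\psi_i(Y_i))^+\big]\ge\sum_i\mathbb P[Y_i\le z_i]\int\big(\psi_i-\psi_i(z_i)\big)^+\,\mathrm d\mu_i.$$

Since $\mathbb P[Y_i\le z_i]\ge\frac12$, the proof is complete. ∎

*Proof of Theorem 3.2.* In (i), the inequality $V_k\le V$ is immediate. For the other inequality, fix an optimizer $(x,\psi)$ of (Primal) with non-decreasing potentials, and fix medians $z_i$. Define

$$\bar z:=\max_iz_i,\qquad h:=\lceil k/2\rceil,\qquad\theta:=\frac{\bar z}{k-h+1},\qquad\psi_i^+:=\big(\psi_i-\psi_i(z_i)\big)^+,$$

$$a_i:=\min\{t\in G:\psi_i(t)\ge\psi_i(z_i)-\theta\}.$$

Note that $a_i\le z_i\le\bar z$. Fix a *screening order* of the bidders in which $a_i$ is non-decreasing. This order does not depend on the bids.

**Step 1: construction.** Fix $\ell\in[h]$. Given $v$, let $S:=S(v)$ and $w:=w(v)$. A bidder $i\in S$ *qualifies* if $v_i\ge a_i$.

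- If at least $\ell$ bidders qualify, let $j$ be the $\ell$-th of them in the screening order, and let $q:=a_j\vee w$. Note that $v_j\ge q$.
- Otherwise, write $j:=\bot$ and let $q:=\bar z\vee w$.

Let $I:=\{i\in S\setminus\{j\}:v_i\ge q\}$. Define $u\in G^n$ by $u_i:=v_i$ for $i\in I$ and $u_i:=q$ for $i\notin I$. All bids outside $S$ are at most $w\le q$, so

$$u_i\ge v_i\qquad\forall i\ne j. \tag{A.2}$$

Set $x_i^\ell(v):=x_i(u)$ for $i\in I$. If $j\ne\bot$, set $x_j^\ell(v):=\sum_{i\notin I}x_i(u)$. All other bidders receive nothing. The total allocation is at most $1$, it depends only on $\rho(v)$, and it vanishes outside $S$.

**Step 2: monotonicity and payments.** Call bidder $i$ *served* if $i\in I$ or $i=j$. We claim that if a served bidder $i$ raises the bid $v_i$, then $S$, $w$, $j$, $q$, and $I$ do not change.

Since $i\in S$, neither $S$ nor $w$ changes, and neither does the qualification of any other bidder. If $i$ already qualified, the claim follows. If $i$ did not qualify, then $i\in I$ and

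$$q\le v_i<a_i\le\bar z.$$

This forces $j\ne\bot$ and $a_j\le q<a_i$. Thus, $i$ comes after $j$ in the screening order, and $j$ remains the $\ell$-th qualifying bidder. This proves the claim.

Fix $i$ and $v_{-i}$, and suppose that $i$ is served at some bid. By the claim, the bids at which $i$ is served form a set $G\cap[t_0,\infty)$ on which $S,w,j,q,I$ are constant. Moreover, $t_0\ge q$. On this set, $x_i^\ell(\cdot,v_{-i})$ equals $x_i(\cdot,u_{-i})$ if $i\in I$, and it is constant if $i=j$. Below $t_0$, it vanishes. Hence, $x^\ell\in\mathcal X_k$. Lemma A.1 also gives

$$p_i^{x^\ell}(v)\ge p_i^x(u)\quad\forall i\in I,\qquad\sum_{i\notin I}p_i^x(u)\le q\sum_{i\notin I}x_i(u)\le q, \tag{A.3}$$

and, if $j\ne\bot$,

$$p_j^{x^\ell}(v)\ge q\sum_{i\notin I}x_i(u). \tag{A.4}$$

**Step 3: revenue.** Suppose first that $j\ne\bot$. By (A.3) and (A.4), $R_{x^\ell}(v)\ge R_x(u)\ge\Psi(u)$. We also have $\psi_j(u_j)\ge\psi_j(a_j)\ge\psi_j(z_j)-\theta$. Together with (A.2), this yields

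$$R_{x^\ell}(v)\ge\Psi(v)-\theta-\psi_j^+(v_j). \tag{A.5}$$

Suppose next that $j=\bot$. Then at least $k-h+1\ge1$ bidders in $S$ do not qualify. Each such bidder $i$ satisfies $w\le v_i<a_i\le\bar z$. Hence, $q=\bar z=u_i$, and the minimality of $a_i$ gives

$$\psi_i(u_i)\ge\psi_i(z_i)>\psi_i(v_i)+\theta.$$

By (A.2) and (A.3),

$$R_{x^\ell}(v)\ge\Psi(u)-\bar z\ge\Psi(v)+(k-h+1)\theta-\bar z=\Psi(v). \tag{A.6}$$

**Step 4: averaging.** Let $\bar x:=\frac1h\sum_{\ell=1}^hx^\ell\in\mathcal X_k$. At a fixed profile, different values of $\ell$ with $j\neq\bot$ select different bidders $j$. Therefore, (A.5) and (A.6) imply

$$R_{\bar x}(v)\ge\Psi(v)-\theta-\frac1h\sum_{i=1}^n\psi_i^+(v_i)\qquad\forall v\in\Omega.$$

The right-hand side is a sum of univariate functions, so it has the same integral under all couplings. By Theorem 3.1(iii), the guarantee of $\bar x$ is at least

$$V-\frac{2V}{k-h+1}-\frac{2V}h\ge\Big(1-\frac8k\Big)V.$$

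This proves (i).

To prove (ii), let $v^0$ be the profile in which every bidder has the lowest possible value. Let $v^j$ be obtained from $v^0$ by raising the value of bidder $j\in[k]$ to $H^j$. Give $v^j$ mass $1/(kH^j)$, and give $v^0$ the remaining mass. This is a coupling of the marginals.

Consider $x\in\mathcal X$ that sells only to the $k$ highest bidders, and let $X:=\sum_{j\in[k]}x_j(v^0)\le1$. Bidder $k+1$ is not served at $v^0$, so $R_x(v^0)\le X+1/H$. At $v^j$, the total value of the allocation is at most $H^j$. By (A2), bidder $j$ keeps a utility of at least $(H^j-2)x_j(v^0)$, and the other utilities are non-negative. Hence, $R_x(v^j)\le H^j-(H^j-2)x_j(v^0)$. The expected revenue is at most

$$X+\frac1H+1-\frac Xk+\frac2H\le2-\frac1k+\frac3H.$$

Since $V\ge2-1/H$, letting $H\to\infty$ completes the proof. ∎

### A.4. Proof of results in Section 4

*Proof of Lemma 4.1.* A list of $k+1$ distinct bidders with bids belongs to $\mathcal R$ exactly when it is correctly ranked and all sets $B_i(r)$ are non-empty. Thus, $\mathcal R$ can be enumerated in time $(nm)^{O(k)}$.

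Use one variable $x_i(r)\ge0$ for each $r\in\mathcal R$ and each of its first $k$ bidders $i$, and impose $\sum_ix_i(r)\le1$. For such $i$ and $r$, and for $t\in G$, define $y_{i,r}(t)$ as follows. If bidder $i$ with bid $t$ outranks the last entry of $r$, let $y_{i,r}(t):=x_i(r')$, where $r'$ is obtained by changing this bid in $r$ and sorting again. Otherwise, let $y_{i,r}(t):=0$.

Then $x_i(t,v_{-i})=y_{i,r}(t)$ for every $v\in\rho^{-1}(r)$. If bidder $i$ is among the first $k$ for no bid, then $x_i(\cdot,v_{-i})$ vanishes. Consequently, $x\in\mathcal X_k$ if and only if all functions $y_{i,r}$ are non-decreasing. Moreover,

$$R_x(v)=\sum_{i\in S(v)}P[y_{i,\rho(v)}](v_i).$$

This proves (i).

For given $x$ and $\psi$, feasible variables $\xi_i(r)$ exist exactly when $\sum_i\max_{t\in B_i(r)}\psi_i(t)\le R_x(r)$ for all $r$. Since $\rho^{-1}(r)=\prod_iB_i(r)$, this is equivalent to $\Psi\le R_x$ on $\Omega$. Statement (ii) now follows from (A.1).

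For (iii), let $Y\sim\pi\in\Gamma(\mu)$. The laws of $\rho(Y)$ and of the pairs $(Y_i,\rho(Y))$ are feasible for (4.1), with objective $\int R_x\,\mathrm d\pi$. Conversely, apply the sampling procedure to a feasible solution of (4.1). It produces a profile $v$ with marginals $\mu_i$ and with $v\in\prod_iB_i(r)$ almost surely. Hence, $\rho(v)=r$, and the expected revenue equals the objective of (4.1). ∎

*Proof of Theorem 4.2.* If $k\ge n$, then $|\Omega|\le m^k$, and the claims follow from Theorem 3.1(i) and (A.1). Otherwise, the algorithm solves two explicit linear programs with $(nm)^{O(k)}$ variables and constraints. The coefficients of the first have length $L^{O(1)}$, and those of the second are computed from a basic optimal solution of the first. Polynomial-time linear programming gives (i). Since $8/k\le\varepsilon<1$, statement (ii) follows from Theorem 3.2(i). Statement (iii) follows from Lemma 4.1. ∎

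*Proof of Corollary 4.3.* As in the proof of Lemma 2.2, each bidder faces a random price in $G$ that does not depend on that bidder's own bid. A value meets such a price exactly when its rounded value does. Hence, the extension is a mechanism. Rounding maps $\Gamma(\mu)$ into $\Gamma(\mu^\delta)$, so its guarantee is at least $V^{\rm LB}$.

It remains to show that $V(\mu)\le V(\mu^\delta)+\delta$. For $g\in G$, choose a Borel map

$$Q_i(g,\cdot):[0,1]\to[g,g+\delta)\cap[0,\bar v]$$

that sends the Lebesgue measure to $\mu_i$ conditioned on this cell. If the cell has zero mass, take $Q_i(g,\cdot)\equiv g$. Let $U$ be distributed according to an optimizer of (Dual) for $\mu^\delta$, and let $\zeta$ be uniform on $[0,1]^n$ and independent of $U$. Then $Q(U,\zeta):=(Q_i(U_i,\zeta_i))_{i\in[n]}$ has law in $\Gamma(\mu)$.

Let $(x,p)$ be a Borel mechanism. For fixed $\zeta$, the rule $x^\zeta(u):=x(Q(u,\zeta))$ is monotone on $G^n$. Apply Lemma 2.2(i) to the restriction of $(x,p)$ to the finite set $Q(G^n,\zeta)$. Since $Q_i(g,\zeta_i)<g+\delta$, formula (2.1) gives

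$$p_i(Q(u,\zeta))\le p_i^{x^\zeta}(u)+\delta\,x_i^\zeta(u).$$

Summing over $i$ and integrating, first over $U$ and then over $\zeta$, bounds the expected revenue of $(x,p)$ by $V(\mu^\delta)+\delta$. ∎

### A.5. Proof of results in Section 5

*Proof of Proposition 5.2.* For $S\subseteq[N]$, let $v^S$ be the profile with $v_0=\eta$, with $v_j=2$ for $j\in S$, and with $v_j=1$ for $j\in[N]\setminus S$. We call these profiles *low*. Let $\mathbf S$ be a uniformly random subset of $[N]$. Note that $\sum_{j\in[N]}\kappa_j=1$ and $\Psi(v^S)=(2-\eta)\kappa(S)$.

**Lower bound.** Let $\chi_j(S):=1$ if $j\in S$, and $\chi_j(S):=-1$ otherwise. Define

$$d_j(S):=\tfrac12\,\mathbb E\big[\phi(\mathbf S\cup\{j\})-\phi(\mathbf S\setminus\{j\})\ \big|\ \mathbf S\cap[j-1]=S\cap[j-1]\big]\in\big[-\tfrac{\kappa_j}2,0\big].$$

Revealing the elements of $\mathbf S$ one at a time gives the martingale decomposition

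$$\phi(S)-\bar\phi=\sum_{j=1}^N\chi_j(S)d_j(S).$$

Let $y_j(S):=\eta\big(d_j(S)+\kappa_j/2\big)\in[0,\eta\kappa_j/2]$. This number does not depend on whether $j\in S$. At low profiles, allocate

$$x_j(v^S):=\begin{cases}\kappa_j&j\in S,\\y_j(S)&j\in[N]\setminus S,\end{cases}\qquad x_0(v^S):=\min\Big\{\kappa_0,\ 1-\sum_{j=1}^Nx_j(v^S)\Big\}.$$

At every other profile, give the item to the largest index $J$ with $v_J=H_J$. The total allocation is at most $1$. If all other bids are low, the allocation of bidder $j\in[N]$ takes the values $y_j\le\kappa_j\le1$ as the bid increases, and that of bidder $0$ increases to $1$. If some other bid is not low, a bidder receives nothing below the top value. Hence, $x\in\mathcal X$.

Consider a profile that is not low. Bidder $J$ receives at most $\kappa_J$ at lower bids, and hence pays at least $(1-\kappa_J)H_J$. On the other hand,

$$\Psi(v)\le\psi_J(H_J)+\sum_{i<J}H_i+2.$$

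Since $3H^J\ge3+\sum_{i<J}H_i$, we obtain $R_x(v)-\Psi(v)\ge1\ge\eta/2+\eta\bar\phi$.

At $v^S$, bidder $j\in S$ pays $2\kappa_j-y_j(S)$, and bidder $j\in[N]\setminus S$ pays $y_j(S)$. Bidder $0$ pays $\eta x_0(v^S)\ge\eta(\phi(S)-\eta/2)$. Moreover,

$$\sum_{j=1}^N\chi_j(S)y_j(S)=\eta\big(\phi(S)-\bar\phi\big)+\eta\big(\kappa(S)-\tfrac12\big).$$

Therefore,

$$R_x(v^S)=2\kappa(S)-\sum_{j=1}^N\chi_j(S)y_j(S)+\eta x_0(v^S)\ge\Psi(v^S)+\frac\eta2+\eta\bar\phi-\frac{\eta^2}2.$$

This proves the lower bound. In particular, $c^*\ge0$.

**Upper bound.** Let $x\in\mathcal X$ satisfy $R_x\ge\Psi+c^*$. Fix a low profile $v$ and a bidder $0\le j\le N$, and let $v':=(H_j,v_{-j})$. By (2.1), bidder $j$ pays at most $2+H_j(1-x_j(v))$ at $v'$. The other bidders pay at most $2$ in total. Since $R_x(v')\ge\Psi(v')\ge\psi_j(H_j)$, it follows that

$$x_j(v)\le\kappa_j+\frac3H+\frac4{H_j}\le\kappa_j+\frac7H. \tag{A.7}$$

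For $j\in[N]\setminus S$, formula (2.1) gives

$$p_j^x(v^S)+p_j^x(v^{S\cup\{j\}})=2x_j(v^{S\cup\{j\}}).$$

With $X(S):=\sum_{j\in S}x_j(v^S)$, we thus have

$$\mathbb E[R_x(v^{\mathbf S})]=\mathbb E\big[2X(\mathbf S)+\eta x_0(v^{\mathbf S})\big].$$

By (A.7) and feasibility,

$$X(S)\le\kappa(S)+\frac{7N}H,\qquad x_0(v^S)\le\min\{\kappa_0,1-X(S)\}+\frac7H.$$

The function $s\mapsto2s+\eta\min\{\kappa_0,1-s\}$ is non-decreasing and $2$-Lipschitz. Hence,

$$\mathbb E[R_x(v^{\mathbf S})]\le\mathbb E\big[2\kappa(\mathbf S)+\eta\phi(\mathbf S)\big]+\frac{21N}H=1+\eta\bar\phi+\frac{\eta^2}2.$$

Subtracting $\mathbb E[\Psi(v^{\mathbf S})]=1-\eta/2$ gives the upper bound. ∎

*Proof of Theorem 5.1.* We use the following result of Grötschel, Lovász, and Schrijver [13, Section 4.3]. Let $K$ be a compact convex set, given with an inner ball, an outer ball, and a weak membership oracle. For a rational point and a rational $\delta>0$, such an oracle correctly asserts either that the point is within $\delta$ of $K$, or that the $\delta$-ball around it is not contained in $K$. Then the minimum of a linear function over $K$ can be approximated within $\delta$ in oracle time polynomial in the dimension, the encoding lengths of the data, and $\log(1/\delta)$.

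For the sets $\Omega_j$ and potentials $\psi_j$ of Section 5.1, define

$$f(\mu):=V(\mu)-\sum_{j=0}^N\int\psi_j\,\mathrm d\mu_j\qquad\forall\mu\in\prod_{j=0}^N\mathcal P(\Omega_j).$$

The feasible set of (Primal) is a polyhedron that does not depend on $\mu$. By Theorem 3.1(i), $f$ is therefore convex and piecewise affine. Theorem 3.1(i) and the minimax theorem also give

$$\min_\mu f(\mu)=\min_{\pi\in\mathcal P(\Omega)}\max_{x\in\mathcal X}\int(R_x-\Psi)\,\mathrm d\pi=c^*.$$

Identify $\mu$ with the masses of all points other than the lowest point of each $\Omega_j$. These vectors form a full-dimensional polytope $D\subset\mathbb R^{2N+1}$. We have $|f|\le C:=(N+2)H_N$, and $C$ has polynomial encoding length. Consider

$$K:=\{(\mu,s):\mu\in D,\ f(\mu)\le s\le C+2\}.$$

This compact convex set contains the ball of radius $\frac18$ around $(\frac14,\ldots,\frac14,C+1)$. It is contained in the ball of radius $2C$ around the origin.

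An oracle for the problem in Theorem 5.1 yields a weak membership oracle for $K$. First check that $\mu\in D$ and $s\le C+2$; if not, the point is outside $K$. Then compute $\tilde f$ with $|\tilde f-f(\mu)|\le\delta/2$. If $s\ge\tilde f$, the point is within $\delta$ of $K$. Otherwise, $(\mu,s-\delta)\notin K$. Every query uses marginals with at most three atoms.

Minimizing $s$ over $K$, we compute in polynomial oracle time a number $\hat c$ with $|\hat c-c^*|\le\eta^2/2$. By Proposition 5.2,

$$\Big|\frac{\hat c}\eta-\frac12-\bar\phi\Big|\le\eta=\frac1{4\cdot2^NA}.$$

Since $2^NA\bar\phi$ is an integer, rounding recovers $\bar\phi$ exactly.

Finally, write $\bar\phi_b$ to indicate the dependence on $b$. We have $A\phi(S)=A-\max\{b,\sum_{j\in S}a_j\}$. For $b<A$, it follows that

$$2^NA\,(\bar\phi_b-\bar\phi_{b+1})=\Big|\Big\{S\subseteq[N]:\sum_{j\in S}a_j\le b\Big\}\Big|.$$

For $b\ge A$, the count is $2^N$. This completes the reduction. ∎
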